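\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[Partial integrability of Anosov flows]{Partial integrability and symmetries of codimension one Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a transitive codimension one Anosov flow is a constant roof suspension as soon as its strong foliations are jointly integrable along a single strip. For every other such flow, non-integrability is uniform along all large connected subsets of the strong leaves. We deduce that these flows have finite index in the group of all homeomorphisms commuting with their time-one map. No genericity, invariant volume or smoothness of the foliations is assumed. The main tool is a Margulis lemma for the stable holonomy, obtained from the structure theory of approximate groups.
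\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The strong stable and strong unstable foliations of an Anosov flow depend on the speed at which its orbits are travelled. Their relative position governs properties that an orbit equivalence cannot detect, such as mixing and the presence of symmetries.

More precisely, a small quadrilateral whose sides lie alternately in strong stable and strong unstable leaves closes up only after a short piece of orbit is added. The duration of that piece is the \emph{temporal distance}, and the two foliations are \emph{jointly integrable} if it always vanishes. This happens for suspensions with a constant roof function.

Plante \cite{Pl} proved the converse for flows of codimension one, that is, when one of the strong foliations has dimension one. Quantitative forms of non-integrability later became a basic tool, notably in the work of Dolgopyat \cite{Do} on decay of correlations. Verjovsky \cite{Ve} showed that codimension one flows are transitive in dimension at least four, and for fifty years they were expected to be orbit equivalent to suspensions. Fenley, Mann and Potrie \cite{FMP} recently found counterexamples, so there is at present no model to which questions about these flows can be reduced.

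Suppose that the unstable leaves are lines. In dimension at least four the stable leaves have several directions, and Plante's theorem provides non-integrability in only one of them. This leaves the following problem: \emph{can the unstable foliation be jointly integrable with a part of the stable foliation without being so with all of it?} Gogolev and Rodriguez Hertz met this problem in their study of smooth rigidity. They excluded such a subfoliation for a $C^1$ open and $C^\infty$ dense set of volume preserving flows \cite[Section~4]{GRH}. For a related problem on Anosov diffeomorphisms of tori, see \cite{GS}.

A second problem is \emph{to decide which of these flows have infinitely many symmetries, modulo the flow itself.} Bakker, Fisher and Hasselblatt \cite{BFH} proved discreteness results for centralizers of flows, and triviality of the smooth centralizer for generic hyperbolic flows. Constant roof suspensions may have infinitely many symmetries \cite[Section~5]{Ob}. Damjanovi\'c, Wilkinson and Xu \cite{DWX} determined the smooth centralizers of time-$T$ maps of negatively curved locally symmetric geodesic flows and of their conservative perturbations, and asked what happens for other Anosov flows. Barthelm\'e and Gogolev \cite{BG} obtained results in dimension three, using the topology of $3$-manifolds.

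In this work we solve both problems for all transitive flows of codimension one: in each case the constant roof suspensions are the only exception. Our results concern the flow with its given time parameter. We do not treat perturbations of its time-$T$ maps, nor the classification up to orbit equivalence.

The proof goes as follows. A long connected set with very small temporal distance produces deck transformations that act on an interval of weak stable leaves as maps $\varepsilon$-close to the identity. These maps are holonomies along stable paths whose length is only polynomial in $1/\varepsilon$. A theorem of Breuillard, Green and Tao \cite{BGT} then shows that such transformations generate a virtually nilpotent group. On the other hand, after renormalization they approximate the translations along any prescribed unstable line. If some temporal distance is not zero, the translations along two nearby lines yield a free semigroup, which is impossible. Extracting local flows from elements close to the identity is an idea from one-dimensional dynamics, used by Nakai \cite{Na} and Rebelo \cite{Re}. The link between polynomial growth of leaves and nilpotent holonomy goes back to Carri\`ere \cite{Ca}, in the setting of Riemannian foliations.

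The paper is arranged in the following way. Section~\ref{s.results} contains the precise statements. In Section~\ref{s.prelim} we introduce the Margulis parametrization and estimate the holonomy maps. In Section~\ref{s.main} we prove the Margulis lemma and the uniform non-integrability. Section~\ref{s.cent} deals with centralizers, and Section~\ref{s.appl} with examples.

\section{Statement of results}\label{s.results}

Let $\varphi=(\varphi_t)_{t\in\R}$ be a smooth Anosov flow on a closed connected Riemannian manifold $M$, with strong stable and strong unstable foliations $W^s$ and $W^u$. We always assume that
\begin{equation}\tag{$\ast$}\label{standing}
\text{$\varphi$ is transitive and the leaves of $W^u$ have dimension one.}
\end{equation}
Transitivity is automatic if $\dim M\ge4$ \cite{Ve}, and flows with one-dimensional stable leaves are covered by reversing time. We denote by $d_s,d_u$ the distances along the strong leaves and by $W^s_r(x),W^u_r(x)$ the corresponding closed balls. Subsets of a leaf carry the topology and the distance of that leaf. We call $\varphi$ a \emph{constant roof suspension} if it has a global cross-section with constant return time.

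\subsection{Partial integrability}
Fix a small scale $r_0>0$ for the local product structure. Given $y\in W^s_{r_0}(x)$ and $z\in W^u_{r_0}(x)$, there are a unique point $w\in W^u_{\mathrm{loc}}(y)$ and a unique small number $\Delta=\Delta(x,y,z)$ such that
\[
z\in W^s_{\mathrm{loc}}(\varphi_\Delta(w)).
\]
This number is the temporal distance. Our first result says that it is bounded away from zero somewhere on every large connected set, whatever the shape of that set.

\begin{maintheorem}\label{t.A}
Assume that $\varphi$ satisfies \eqref{standing} and is not a constant roof suspension. For each $0<r\le r_0$ there are $R,\delta>0$ with the following property. Every connected subset of a strong stable leaf with diameter at least $R$ contains points $x,y$ such that $d_s(x,y)\le r$ and
\[
|\Delta(x,y,z)|\ge\delta\quad\text{for some } z\in W^u_r(x).
\]
\end{maintheorem}

We keep the same notation for the flow and its foliations lifted to the universal cover $\tM$. Let $X$ be a connected subset of a strong stable leaf of $\tM$ with more than one point. We say that $X$ \emph{spans an integrable strip} if every strong stable leaf that meets one of the lines $W^u(x)$, $x\in X$, meets all of them.

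A \emph{subfoliation} of $W^s$ is a continuous foliation $\mathcal F$ of $M$ whose leaves have positive dimension and lie in strong stable leaves. It is \emph{jointly integrable} with $W^u$ if $W^u_{\mathrm{loc}}(y)$ meets $\mathcal F_{\mathrm{loc}}(z)$ whenever $y\in\mathcal F_{\mathrm{loc}}(x)$ and $z\in W^u_{\mathrm{loc}}(x)$ are close enough to $x$.

\begin{maincorollary}\label{c.B}
Assume that $\varphi$ satisfies \eqref{standing}. If some set spans an integrable strip, or if some subfoliation of $W^s$ is jointly integrable with $W^u$, then $\varphi$ is a constant roof suspension.
\end{maincorollary}

Neither the strip nor the subfoliation is required to be invariant under the flow.

\subsection{Symmetries}
For $T\neq0$ let $\mathcal Z(\varphi_T)$ be the group of all homeomorphisms of $M$ that commute with $\varphi_T$.

\begin{maintheorem}\label{t.C}
Assume that $\varphi$ satisfies \eqref{standing} and is not a constant roof suspension. Then $\{\varphi_t:t\in\R\}$ has finite index in $\mathcal Z(\varphi_T)$ for every $T\ne0$.
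\end{maintheorem}

The same conclusion follows for the centralizer in any group of diffeomorphisms containing the flow.

\section{Preliminaries}\label{s.prelim}

Until the end of Section~\ref{s.cent} we assume that $\varphi$ satisfies \eqref{standing} and is not a constant roof suspension. The letter $C$ stands for positive constants, independent of the points involved, whose value may change from line to line. We fix $K\ge1$ and $\lambda>0$ such that $\varphi_t$ is $e^{K|t|}$-Lipschitz for the distances $d,d_s,d_u$, and such that for $t\ge0$ the maps $\varphi_t$ and $\varphi_{-t}$ multiply $d_s$ and $d_u$, respectively, by at most $Ke^{-\lambda t}$. By uniform transversality, in the definition of the temporal distance we have
\begin{equation}\label{e.lp}
|\Delta|+d_s\big(z,\varphi_\Delta(w)\big)\le C\big(d_s(x,y)+d_u(x,z)\big).
\end{equation}

\subsection{Classical facts}
We use the following results.
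\begin{enumerate}
\item[(P1)] The flow is topologically mixing, and every weak unstable leaf is dense \cite{Pl}.
\item[(P2)] A flow satisfying \eqref{standing} is a constant roof suspension if and only if $W^s$ and $W^u$ are jointly integrable \cite[Section~3]{Pl}.
\item[(P3)] In $\tM$, a weak stable leaf meets a strong unstable leaf at most once, and a strong stable leaf meets an orbit at most once. This expresses the fact that no closed transversal to the weak stable foliation and no closed orbit is null-homotopic \cite{PT,Ve}.
\end{enumerate}

We may assume that $W^u$ is oriented. Indeed, otherwise we lift the flow to the double cover that orients $W^u$. The lift is transitive, and by (P2) it is not a constant roof suspension. The statements of Theorem~\ref{t.A} and Corollary~\ref{c.B} are not affected. Moreover, the elements of $\mathcal Z(\varphi_T)$ preserve $W^u$ and so lift canonically to this cover. Hence Theorem~\ref{t.C} for the lift implies it for $\varphi$. After a linear change of time we also assume that $\varphi$ has topological entropy one.

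\subsection{The Margulis parametrization}
The next statement collects results of Margulis \cite{Mg}, Marcus \cite{Mc}, and Bowen and Marcus \cite{BM}.

\begin{theorem}\label{t.margulis}
There is a continuous flow $(u_s)_{s\in\R}$ on $M$ whose orbits are the oriented strong unstable leaves and which satisfies
\begin{equation}\label{e.comm}
\varphi_t\circ u_s=u_{e^ts}\circ\varphi_t .
\end{equation}
The measures on the weak unstable leaves given by $e^t\,ds\,dt$ in the coordinates $(s,t)\mapsto\varphi_tu_s(x)$ are invariant under holonomy along $W^s$. Up to a constant factor, they form the only invariant transverse measure of $W^s$.
\end{theorem}

We may replace $u_s$ by $u_{cs}$ for any $c>0$. Given $0<r\le r_0$, we use this freedom to ensure that
\begin{equation}\label{e.norm}
u_s(x)\in W^u_r(x)\quad\text{for all $x$ and all $|s|\le10$.}
\end{equation}
Constants may depend on this choice.

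\subsection{Holonomy maps}
From now on we work in $\tM$, with deck group $\Gamma=\pi_1(M)$. Let $x,y\in\tM$, and suppose that the weak stable leaf of $u_s(x)$ meets $W^u(y)$. By (P3) there are unique numbers $\sigma=\sigma_{x,y}(s)$ and $\tau=\tau_{x,y}(s)$ such that
\[
u_s(x)\in W^s\big(\varphi_\tau u_\sigma(y)\big).
\]
We denote by $\ell_{x,y}(s)$ the stable distance between these two points. The three functions are defined on the same open subset of $\R$ and are continuous. If $y\in W^s(x)$, then $\sigma_{x,y}(0)=\tau_{x,y}(0)=0$, and $\tau_{x,y}(s)=\Delta(x,y,u_s(x))$ whenever the right-hand side is defined.

In the coordinates of Theorem~\ref{t.margulis}, the strong stable holonomy between the weak unstable leaves of $x$ and $y$ is $(s,t)\mapsto(\sigma_{x,y}(s),t+\tau_{x,y}(s))$. It preserves $e^t\,ds\,dt$, and $\sigma_{x,y}$ is locally increasing. Hence $\sigma_{x,y}$ is of class $C^1$, with
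\begin{equation}\label{e.der}
\sigma_{x,y}'=e^{-\tau_{x,y}}.
\end{equation}
The definitions give $\sigma_{y,x}=\sigma_{x,y}^{-1}$ and, wherever the right-hand sides are defined,
\begin{equation}\label{e.cocycle}
\begin{split}
\sigma_{x,z}(s)&=\sigma_{y,z}\big(\sigma_{x,y}(s)\big),\\
\ell_{x,z}(s)&\le\ell_{x,y}(s)+e^{K|\tau_{x,y}(s)|}\,\ell_{y,z}\big(\sigma_{x,y}(s)\big).
\end{split}
\end{equation}
The three functions do not change when one deck transformation is applied to both points. By \eqref{e.comm},
\begin{equation}\label{e.equiv}
\begin{split}
\sigma_{\varphi_t(x),\varphi_t(y)}(s)&=e^t\sigma_{x,y}(e^{-t}s),\\
\sigma_{u_a(x),u_b(y)}(s)&=\sigma_{x,y}(s+a)-b.
\end{split}
\end{equation}

\begin{lemma}\label{l.holder}
There are $\rho>0$ and $0<\alpha\le1$ such that, if $d(x,y)\le\rho$, then $\sigma_{x,y}$ is defined on $[-5,5]$ and for all $s,s'$ in this interval
\begin{enumerate}
\item $\ell_{x,y}(s)\le C$;
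\item $|\sigma_{x,y}(s)-s|+|\tau_{x,y}(s)|\le C\,d(x,y)^\alpha$;
\item $|\tau_{x,y}(s)-\tau_{x,y}(s')|\le C|s-s'|^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We decrease $\alpha$ as needed. For $0<|s|\le1$, the flow at time $\log(1/|s|)$ takes the arc from $x$ to $u_s(x)$ to an arc of $u$-length one, whose Riemannian length lies between two positive constants. Therefore
\begin{equation}\label{e.length}
C^{-1}|s|^{K}\le d_u(x,u_s(x))\le C|s|^{\lambda}.
\end{equation}

Suppose first that $y\in W^s(x)$, with $d_s(x,y)$ bounded by a fixed constant, and that $|s|\le10$. We claim that if $\eta=\min\{d_s(x,y),|s|\}$ is small, then
\begin{equation}\label{e.min}
|\tau_{x,y}(s)|\le C\eta^\alpha .
\end{equation}
We may assume $\eta>0$. If $\eta=d_s(x,y)$, flow the points $x,y,u_s(x)$ backward for time $(2K)^{-1}\log(1/\eta)$. If $\eta=|s|$, flow them forward for time $\frac12\log(1/\eta)$. In both cases the stable side and the unstable side become shorter than $C\eta^\alpha$, while $\tau$ is unchanged. So \eqref{e.min} follows from \eqref{e.lp}.

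Now let $x,y$ be any two nearby points. By the local product structure and \eqref{e.length} we can write $y=\varphi_bu_a(y_0)$, with $y_0\in W^s(x)$ and
\[
d_s(x,y_0)+|a|+|b|\le C\,d(x,y)^\alpha .
\]
By \eqref{e.norm}, the map $\sigma_{x,y_0}$ is defined on $[-10,10]$. We have $\sigma_{x,y}=e^b(\sigma_{x,y_0}-a)$ and $\ell_{x,y}=\ell_{x,y_0}$. Thus (1) follows from \eqref{e.lp}, and (2) from \eqref{e.min} and \eqref{e.der}.

For (3), put $x_1=u_s(x)$ and $y_1=\varphi_{\tau_{x,y}(s)}u_{\sigma_{x,y}(s)}(y)$. These points are at stable distance at most $C$, and $\tau_{x_1,y_1}(s'-s)=\tau_{x,y}(s')-\tau_{x,y}(s)$. So (3) follows from \eqref{e.min} if $|s-s'|$ is small, and from (2) otherwise.
\end{proof}

\subsection{Polynomial growth}
Stable leaves are exponentially distorted in $\tM$, which gives the following bound.

\begin{lemma}\label{l.count}
There is $D>0$ such that, for all $x\in\tM$ and $L\ge2$, at most $L^D$ elements $\gamma\in\Gamma$ satisfy $\gamma x\in W^s_L(\varphi_tu_s(x))$ for some $|s|,|t|\le1$.
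\end{lemma}

\begin{proof}
Two points at stable distance at most $L$ come within distance $K$ after time $\lambda^{-1}\log L$. Hence every such $\gamma$ satisfies $d(\gamma x,x)\le C\log L$. Since $M$ is compact, the number of $\gamma$ with $d(\gamma x,x)\le Q$ is at most $Ce^{CQ}$, uniformly in $x$.
\end{proof}

We also need the following form of Gromov's theorem, which requires polynomial growth at a single scale \cite[Theorem~1.13]{BGT}.

\begin{theorem}[Breuillard, Green and Tao]\label{t.bgt}
For every $q>0$ there is $m_0(q)$ with the following property. Let $G$ be a group generated by a finite symmetric set $S$ containing the identity. If $|S^m|\le m^q|S|$ for some $m\ge m_0(q)$, then $G$ is virtually nilpotent.
\end{theorem}

\section{Uniform non-integrability}\label{s.main}

In this section we prove Theorem~\ref{t.A} and Corollary~\ref{c.B}. By (P3), each $x\in\tM$ gives an injective chart for the space of weak stable leaves, sending $s$ to the leaf of $u_s(x)$. In this chart an element $\gamma\in\Gamma$ acts as
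\[
\gamma_x:=\sigma_{\gamma x,x}.
\]
We have $(\gamma^{-1})_x=(\gamma_x)^{-1}$, and $(\gamma\beta)_x$ extends $\gamma_x\circ\beta_x$. We say that $\gamma$ is \emph{$(\varepsilon,L)$-small at $x$} if $\gamma_x$ is defined on $[-1,1]$ and on this interval
\[
|\gamma_x(s)-s|\le\varepsilon,\qquad|\log\gamma_x'(s)|\le\varepsilon,\qquad\ell_{\gamma x,x}(s)\le L .
\]
The next result is our Margulis lemma.

\begin{proposition}\label{p.margulis}
For every $A\ge1$ there is $\varepsilon_0>0$ such that, for all $0<\varepsilon\le\varepsilon_0$ and all $x\in\tM$, the elements that are $(\varepsilon,\varepsilon^{-A})$-small at $x$ generate a virtually nilpotent group.
\end{proposition}

\begin{proof}
Put $L=\varepsilon^{-A}$, and let $S$ consist of these elements and their inverses. This set contains the identity, and it is finite by Lemma~\ref{l.count}. Assume $\varepsilon\le1/4$. For every $\gamma\in S$ and $|s|\le1/2$ we then have
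\begin{equation}\label{e.letter}
\gamma u_s(x)\in W^s_{e^KL}\big(\varphi_\tau u_{s'}(x)\big)\quad\text{with }|s'-s|\le\varepsilon,\ |\tau|\le\varepsilon .
\end{equation}

Let $m=\lfloor1/(2\varepsilon)\rfloor$. We claim that every $\beta\in S^j$ with $j\le m$ satisfies
\[
\beta x\in W^s_{je^{2K}L}\big(\varphi_tu_s(x)\big)\quad\text{for some }|s|,|t|\le j\varepsilon .
\]
This is clear for $j=0$. If it holds for $\beta$ and $\gamma\in S$, then $\gamma\beta x$ is at stable distance at most $je^{2K}L$ from $\varphi_t(\gamma u_s(x))$. By \eqref{e.letter}, the latter point is at stable distance at most $e^{2K}L$ from $\varphi_{t+\tau}u_{s'}(x)$. This proves the claim.

Since $L\le(4m)^A$, Lemma~\ref{l.count} gives
\[
|S^m|\le\big(me^{2K}L\big)^D\le m^{D(A+2)}
\]
when $\varepsilon$ is small in terms of $A$. The exponent does not depend on $\varepsilon$ or $x$, so Theorem~\ref{t.bgt} applies once $m\ge m_0(D(A+2))$.
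\end{proof}

Now fix $0<r\le r_0$, normalize $u$ as in \eqref{e.norm}, and \emph{suppose that the conclusion of Theorem~\ref{t.A} fails for this $r$}. We first produce small elements.

\begin{lemma}\label{l.small}
There is $A\ge1$ such that, for every sufficiently small $\varepsilon>0$, some $\gamma\ne1$ is $(\varepsilon,\varepsilon^{-A})$-small at some point of $\tM$.
\end{lemma}

\begin{proof}
Let $n=\dim M$ and let $\eta>0$ be small. Choose $N\le C\eta^{-n}$ such that among any $N+1$ points of $M$ there are two at distance less than $\eta$. By assumption there is a connected subset $X$ of a strong stable leaf, with diameter at least $(N+2)r$, such that
\[
|\Delta(x,y,z)|<\eta/N\quad\text{whenever }x,y\in X,\ d_s(x,y)\le r,\ z\in W^u_r(x).
\]
We lift its leaf to $\tM$.

Take a maximal $r/3$-separated subset of $X$, and join two of its points when their stable distance is less than $2r/3$. The open balls of radius $r/3$ about these points cover the connected set $X$, so the resulting graph is connected. By the bound on the diameter, the graph contains a path with distinct vertices $x_0,\dots,x_N$.

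For consecutive vertices, in either order, the map $\sigma$ is defined on $[-10,10]$, fixes $0$, and has $|\tau|<\eta/N$ and $\ell\le C$ there. Composing at most $N$ such maps and using \eqref{e.der} and \eqref{e.cocycle}, we see that for all $i,j$ the map $\sigma_{x_i,x_j}$ is defined on $[-1,1]$, where
\begin{equation}\label{e.chain}
|\sigma_{x_i,x_j}(s)-s|\le2\eta,\qquad|\tau_{x_i,x_j}(s)|\le\eta,\qquad\ell_{x_i,x_j}(s)\le CN .
\end{equation}

By the choice of $N$ there are $i\neq j$ and $\gamma\in\Gamma$ with $d(\gamma x_j,x_i)<\eta$. We have $\gamma\ne1$. Otherwise the local product structure would give $x_j\in W^s_{C\eta}(\varphi_tu_s(x_i))$ for some $s,t$. Then (P3) would force $s=t=0$, contradicting $d_s(x_i,x_j)\ge r/3$.

Finally, $\gamma_{x_i}$ extends $\sigma_{\gamma x_j,x_i}\circ\sigma_{x_i,x_j}$. By Lemma~\ref{l.holder}, \eqref{e.cocycle} and \eqref{e.chain}, the element $\gamma$ is $(C\eta^\alpha,C\eta^{-n})$-small at $x_i$. It remains to put $\varepsilon=C\eta^\alpha$ and $A=1+n/\alpha$.
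\end{proof}

Next we conjugate these elements so that they become almost translations near any prescribed point.

\begin{lemma}\label{l.transl}
Given $w\in\tM$ and $\theta>0$, there is $B\ge1$ such that the following holds for every sufficiently small $\varepsilon>0$. There are $\bar w\in\tM$ with $d(w,\bar w)<\theta$, an element $\beta\in\Gamma$, and a number $\kappa$ with $B^{-1}\varepsilon^{1/3}\le|\kappa|\le B\varepsilon^{1/3}$, such that $\beta_{\bar w}$ is defined on $[-5,5]$ and satisfies there
\[
|\beta_{\bar w}(s)-s-\kappa|\le B\varepsilon,\qquad|\log\beta_{\bar w}'(s)|\le\varepsilon,\qquad\ell_{\beta\bar w,\bar w}(s)\le B\varepsilon^{-A}.
\]
\end{lemma}

\begin{proof}
Let $\gamma\ne1$ be $(\varepsilon,\varepsilon^{-A})$-small at $x$, and put $a=\gamma_x(0)$. We first check that $a\ne0$. Otherwise $\gamma x\in W^s(\varphi_\tau(x))$ with $|\tau|\le\varepsilon$, and so $d(\gamma\varphi_t(x),\varphi_t(x))\le C\varepsilon$ for large $t$. This is impossible for small $\varepsilon$, because non-trivial deck transformations move all points by a definite amount.

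Define $t$ by $e^t|a|=\varepsilon^{1/3}$, so that $e^t\ge\varepsilon^{-2/3}$, and let $y=\varphi_t(x)$. By \eqref{e.equiv} we have $\gamma_y(s)=e^t\gamma_x(e^{-t}s)$. Since $t>0$, for $|s|\le\varepsilon^{-2/3}$ we get
\begin{equation}\label{e.expanded}
|\gamma_y(s)-s-e^ta|\le2\varepsilon|s|,\qquad|\log\gamma_y'(s)|\le\varepsilon,\qquad\ell_{\gamma y,y}(s)\le K\varepsilon^{-A}.
\end{equation}

By (P1) and compactness there is $Q$, depending only on $w$ and $\theta$, for which we can find $|b|,|c|\le Q$ and $g\in\Gamma$ such that $\bar w=g\varphi_bu_c(y)$ is $\theta$-close to $w$. Put $\beta=g\gamma g^{-1}$ and $\kappa=e^{b+t}a$. Again by \eqref{e.equiv},
\[
\beta_{\bar w}(s)=e^b\big(\gamma_y(e^{-b}s+c)-c\big),
\]
and the stable distances are multiplied by at most $e^{KQ}$. The conclusion now follows from \eqref{e.expanded}.
\end{proof}

We can now finish the proof of Theorem~\ref{t.A}. By Lemma~\ref{l.holder} there is $0<\rho_1\le\rho/3$ such that $|\sigma_{x,y}(s)-s|$ and $|\tau_{x,y}(s)|$ are at most $1/10$ on $[-5,5]$ whenever $d(x,y)\le3\rho_1$. By (P2), the foliations $W^s$ and $W^u$ are not jointly integrable. So there are $w\in\tM$ and $v\in W^s_{\rho_1}(w)$ such that $\tau_{v,w}$ does not vanish identically on $[-1,1]$. Write $\sigma=\sigma_{v,w}$. Since $\tau_{v,w}(0)=0$, by \eqref{e.der} there are $p,q\in[-1,1]$ with $\sigma'(q)<\sigma'(p)$.

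The map
\[
F(s)=\sigma\big(\sigma^{-1}(s)+q-p\big)+\sigma(p)-\sigma(q)
\]
fixes $o=\sigma(p)$, with derivative $\sigma'(q)/\sigma'(p)<1$. Choose $0<a\le1/10$ such that $F$ is a contraction of $J=[o-a,o+a]$, and then $k$ such that $F^k(J)\subset(o-a/4,o+a/4)$. The two maps
\[
F_+=F^k+a/2\qquad\text{and}\qquad F_-=F^k-a/2
\]
send $J$ to disjoint compact subsets of its interior. Each is a finite composition of translations and of $\sigma$-conjugates of translations, and along these compositions the points of $J$ stay in $[-3/2,3/2]$. The stated property of $F_\pm$ persists when the finitely many factors are replaced by uniformly close maps.

Let $0<\theta\le\rho_1$. Apply Lemma~\ref{l.transl} to $w$ and to $v$, with the same $\varepsilon$ and a common constant $B$. We obtain points $\bar w,\bar v$ and corresponding elements $\beta,\zeta\in\Gamma$. Put $\bar\sigma=\sigma_{\bar v,\bar w}$. Since this map extends $\sigma_{w,\bar w}\circ\sigma\circ\sigma_{\bar v,v}$, it is $C\theta^\alpha$-close to $\sigma$ on $[-4,4]$. Moreover,
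\begin{equation}\label{e.change}
\zeta_{\bar w}\quad\text{extends}\quad\bar\sigma\circ\zeta_{\bar v}\circ\bar\sigma^{-1}.
\end{equation}
We show that the group $G=\langle\beta,\zeta\rangle$ has two incompatible properties.

\smallskip
\noindent\emph{The group $G$ has exponential growth.} Suppose that $s$ and $s+c$ belong to $[-2,2]$, and let $j=\lfloor c/\kappa\rfloor$. Each application of $\beta_{\bar w}^{\pm1}$ differs from translation by $\pm\kappa$ by at most $B\varepsilon$. For small $\varepsilon$ the intermediate points therefore stay in $[-3,3]$, and
\[
|(\beta^j)_{\bar w}(s)-s-c|\le|\kappa|+|j|B\varepsilon\le CB^2\varepsilon^{1/3}.
\]
The same holds for powers of $\zeta$ in the chart of $\bar v$. By \eqref{e.change}, in the chart of $\bar w$ these powers approximate the $\bar\sigma$-conjugates of translations.

Fix $\theta$ small enough, which also fixes $B$. Then for all small $\varepsilon$ there are $g_+,g_-\in G$ such that $(g_+)_{\bar w}$ and $(g_-)_{\bar w}$ send $J$ to disjoint subsets of $J$. Thus $g_+$ and $g_-$ send the set $\mathcal J$ of weak stable leaves through $\{u_s(\bar w):s\in J\}$ to disjoint subsets of $\mathcal J$. The $2^m$ positive words of length $m$ in $g_+,g_-$ send $\mathcal J$ to pairwise disjoint sets, so they are distinct elements of $G$.

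\smallskip
\noindent\emph{The group $G$ is virtually nilpotent.} The maps $\bar\sigma^{\pm1}$ have bounded $\tau$ and $\ell$, and $\log\bar\sigma'$ is $\alpha$-H\"older, by Lemma~\ref{l.holder}. Hence \eqref{e.change}, \eqref{e.cocycle} and Lemma~\ref{l.transl} give, on $[-1,1]$,
\[
|\zeta_{\bar w}(s)-s|\le CB\varepsilon^{1/3},\qquad
|\log\zeta_{\bar w}'(s)|\le CB\varepsilon^{\alpha/3},\qquad
\ell_{\zeta\bar w,\bar w}(s)\le CB\varepsilon^{-A}.
\]
The element $\beta$ satisfies the same bounds. Put $\varepsilon_1=\varepsilon^{\alpha/4}$ and $A_1=4(A+1)/\alpha$. For small $\varepsilon$, both $\beta$ and $\zeta$ are $(\varepsilon_1,\varepsilon_1^{-A_1})$-small at $\bar w$. Since $A_1$ does not depend on $\varepsilon$, Proposition~\ref{p.margulis} applies.

\smallskip
A finitely generated virtually nilpotent group has polynomial growth. This contradiction proves Theorem~\ref{t.A}.

\begin{proof}[Proof of Corollary~\ref{c.B}]
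We keep assuming that $\varphi$ is not a constant roof suspension. Suppose that $X$ spans an integrable strip. Then so does $\varphi_{-t}(X)$ for every $t$. By (P3), we have $\Delta(x,y,z)=0$ whenever $x,y\in\varphi_{-t}(X)$ and this quantity is defined. The diameter of $\varphi_{-t}(X)$ tends to infinity as $t\to+\infty$, which contradicts Theorem~\ref{t.A}.

Suppose now that a subfoliation $\mathcal F$ is jointly integrable with $W^u$, and lift it to $\tM$. There is $c>0$ such that, for nearby points $x,y$ of a local leaf of $\mathcal F$ and $|s|\le c$, the line $W^u(y)$ meets $\mathcal F(u_s(x))$. Then $\tau_{x,y}=0$ on $[-c,c]$, so by \eqref{e.der} the point of intersection is $u_s(y)$. Leaves being connected, $u_s$ maps $\mathcal F(x)$ into $\mathcal F(u_s(x))$ for $|s|\le c$, and hence for all $s$. Therefore every leaf of $\mathcal F$ spans an integrable strip, which we have just excluded.
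\end{proof}

\section{Centralizers}\label{s.cent}

Here we deduce Theorem~\ref{t.C} from Theorem~\ref{t.A}. The first lemma is a standard consequence of expansiveness; compare \cite{BFH,BG}.

\begin{lemma}\label{l.discrete}
Every element of $\mathcal Z(\varphi_T)$ that is uniformly close enough to the identity equals $\varphi_t$ for some small $t$. Every element of $\mathcal Z(\varphi_T)$ commutes with the whole flow.
\end{lemma}

\begin{proof}
If $h\in\mathcal Z(\varphi_T)$ is close to the identity, then the $\varphi_T$-orbits of $x$ and $h(x)$ always stay close. Hence $h(x)=\varphi_{t(x)}(x)$ for a unique small $t(x)$. The function $t(\cdot)$ is continuous and $\varphi_T$-invariant, so it is constant by (P1).

Given $g\in\mathcal Z(\varphi_T)$, apply this to $g\varphi_tg^{-1}$ for small $t$. We obtain a constant $c$ such that $g\varphi_tg^{-1}=\varphi_{ct}$ for all $t$. Taking $t=T$ gives $c=1$.
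\end{proof}

The strong leaves and their local versions are characterized by the distances between orbits. So each $g\in\mathcal Z(\varphi_T)$ preserves the strong and weak foliations, and is continuous for the topologies of the leaves. By the uniqueness in Theorem~\ref{t.margulis}, $g$ multiplies the invariant transverse measure of $W^s$ by a constant $c>0$. For a short interval $I$, the set $\{\varphi_tu_s(x):s\in I,\ 0\le t\le t_0\}$ with $t_0$ small has measure $(e^{t_0}-1)|I|$. Thus $g$ multiplies $u$-lengths by $c$.

The elements that preserve the orientation of $W^u$ form a subgroup of index at most two. For such an element we have $gu_s=u_{cs}g$, so $\varphi_{-\log c}\,g$ belongs to the closed subgroup
\[
\mathcal Z_0=\{h\in\mathcal Z(\varphi_T):hu_s=u_sh\text{ for all }s\}.
\]
It is therefore enough to prove that $\mathcal Z_0$ is finite.

\begin{lemma}\label{l.equi}
The group $\mathcal Z_0$ is equicontinuous.
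\end{lemma}

\begin{proof}
Keeping the normalization of $u$ fixed, choose $0<r_1\le r_0$ such that $W^u_{r_1}(x)\subset\{u_s(x):|s|\le5\}$ for all $x$. Let $R,\delta$ be given by Theorem~\ref{t.A} for $r_1$. By Lemma~\ref{l.holder} there is $a>0$ such that $|\tau_{y,z}|<\delta$ on $[-5,5]$ for all $x\in\tM$ and all $y,z\in W^s_a(x)$.

Let $h$ be a lift to $\tM$ of an element of $\mathcal Z_0$. It commutes with both flows and preserves $W^s$, so $\tau_{h(y),h(z)}=\tau_{y,z}$. The connected set $h(W^s_a(x))$ thus contains no pair of points as in Theorem~\ref{t.A}, and its diameter must be less than $R$. Conjugating by $\varphi_t$ with $t\ge0$, we obtain
\[
h\big(W^s_{ae^{-Kt}}(x)\big)\subset W^s_{KRe^{-\lambda t}}(h(x))\quad\text{for all }x\in\tM .
\]
This is a modulus of continuity along $W^s$ that does not depend on $h$. Every point near $x$ has the form $\varphi_bu_c(y)$, with $y\in W^s(x)$ and $d_s(x,y),|b|,|c|$ uniformly small. Its image is $\varphi_bu_c(h(y))$, and the lemma follows.
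\end{proof}

By the Arzel\`a--Ascoli theorem, $\mathcal Z_0$ is a compact group. By Lemma~\ref{l.discrete}, an element of $\mathcal Z_0$ close to the identity is some $\varphi_t$, and \eqref{e.comm} forces $t=0$. So $\mathcal Z_0$ is also discrete, and hence finite. This completes the proof of Theorem~\ref{t.C}.

\section{Applications}\label{s.appl}

We close with two families to which the results apply, and one which shows that the assumption on the codimension is needed.

\begin{example}
Let $A\in\mathrm{GL}(n,\Z)$ be hyperbolic with exactly one eigenvalue outside the unit circle, and let $\varphi$ be any topologically mixing smooth time change of its suspension. If the stable eigenvalues of $A$ do not all have the same modulus, then $W^s$ has a subfoliation corresponding to the fastest ones. By Corollary~\ref{c.B}, this subfoliation is never jointly integrable with $W^u$, and none of its leaves spans an integrable strip.

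Suppose that $n\ge3$ and that all eigenvalues are real. By Dirichlet's unit theorem, $A$ commutes with a group of toral automorphisms isomorphic to $\Z^{n-1}$. The constant roof suspension therefore has infinite index in its centralizer. By Theorem~\ref{t.C}, every mixing time change has finite index in its own centralizer.
\end{example}

\begin{example}
The flows of Fenley, Mann and Potrie \cite{FMP} are codimension one Anosov flows on circle bundles over closed hyperbolic $3$-manifolds, and they are not orbit equivalent to suspensions. Theorems~\ref{t.A} and~\ref{t.C} apply to each of them, and to every Anosov flow orbit equivalent to one of them.
\end{example}

\begin{example}
Tomter \cite{To} constructed transitive Anosov flows on torus bundles over the unit tangent bundle of a hyperbolic surface, which project to the geodesic flow. They are not suspensions. Their temporal distance is that of the projected points, so $\Delta(x,y,z)=0$ whenever $x$ and $y$ lie in the same fiber. The stable manifolds inside the fibers are unbounded and connected. Thus Theorem~\ref{t.A} fails for these flows, whose strong foliations both have dimension greater than one.
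\end{example}

\begin{thebibliography}{99}

\bibitem{BFH} Bakker, L., Fisher, T., Hasselblatt, B., \emph{Centralizers of hyperbolic and kinematic-expansive flows}, arXiv:1903.10948.

\bibitem{BG} Barthelm\'e, T., Gogolev, A., \emph{Centralizers of partially hyperbolic diffeomorphisms in dimension 3}, Discrete Contin. Dyn. Syst. 41 (2021), pp 4477--4484.

\bibitem{BM} Bowen, R., Marcus, B., \emph{Unique ergodicity for horocycle foliations}, Israel J. Math. 26 (1977), pp 43--67.

\bibitem{BGT} Breuillard, E., Green, B., Tao, T., \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 116 (2012), pp 115--221.

\bibitem{Ca} Carri\`ere, Y., \emph{Feuilletages riemanniens \`a croissance polyn\^omiale}, Comment. Math. Helv. 63 (1988), pp 1--20.

\bibitem{DWX} Damjanovi\'c, D., Wilkinson, A., Xu, D., \emph{Pathology and asymmetry: centralizer rigidity for partially hyperbolic diffeomorphisms}, Duke Math. J. 170 (2021), pp 3815--3890.

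\bibitem{Do} Dolgopyat, D., \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998), pp 357--390.

\bibitem{FMP} Fenley, S., Mann, K., Potrie, R., \emph{Exotic codimension one Anosov flows}, arXiv:2605.25082.

\bibitem{GRH} Gogolev, A., Rodriguez Hertz, F., \emph{Smooth rigidity for codimension one Anosov flows}, arXiv:2112.01595.

\bibitem{GS} Gogolev, A., Shi, Y., \emph{Joint integrability and spectral rigidity for Anosov diffeomorphisms}, arXiv:2207.00704.

\bibitem{Mc} Marcus, B., \emph{Unique ergodicity of the horocycle flow: variable negative curvature case}, Israel J. Math. 21 (1975), pp 133--144.

\bibitem{Mg} Margulis, G. A., \emph{Certain measures associated with U-flows on compact manifolds}, Funct. Anal. Appl. 4 (1970), pp 55--67.

\bibitem{Na} Nakai, I., \emph{Separatrices for non solvable dynamics on $\mathbb C,0$}, Ann. Inst. Fourier 44 (1994), pp 569--599.

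\bibitem{Ob} Obata, D., \emph{Symmetries of vector fields: the diffeomorphism centralizer}, arXiv:1903.05883.

\bibitem{Pl} Plante, J. F., \emph{Anosov flows}, Amer. J. Math. 94 (1972), pp 729--754.

\bibitem{PT} Plante, J. F., Thurston, W. P., \emph{Anosov flows and the fundamental group}, Topology 11 (1972), pp 147--150.

\bibitem{Re} Rebelo, J. C., \emph{Ergodicity and rigidity for certain subgroups of $\mathrm{Diff}^\omega(S^1)$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), pp 433--453.

\bibitem{To} Tomter, P., \emph{Anosov flows on infra-homogeneous spaces}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc. (1970), pp 299--327.

\bibitem{Ve} Verjovsky, A., \emph{Codimension one Anosov flows}, Bol. Soc. Mat. Mexicana 19 (1974), pp 49--77.

\end{thebibliography}

\end{document}
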